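\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}
\title{Hofer's metric and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hofer's metric is not computable. In every even dimension at
least ten there is a product of closed surfaces carrying a computable sequence
of autonomous Hamiltonians whose $k$th time-one map has Hofer norm $1$ if the
$k$th Turing machine halts, and $4/3$ if it does not. The same holds for the
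spectral norm. Consequently it is undecidable whether an autonomous flow
minimizes Hofer length, and no computable family of lower bounds recovers the
Hofer norm. The proof identifies shortcuts with solutions of a Diophantine
equation: a solution gives a circle action that shortens the flow, and the
Seidel class of any shorter path gives a solution.
\end{abstract}

\maketitle

\section{Introduction}

On a closed symplectic manifold $(M,\omega)$, a smooth function
$H\co[0,1]\times M\to\R$ generates a Hamiltonian isotopy
$\{\phi_H^t\}_{0\leq t\leq1}$, whose \emph{Hofer length} is
\[
\osc H=\int_0^1\Bigl(\max_M H(t,\cdot)-\min_M H(t,\cdot)\Bigr)dt.
\]
The maps $\phi_H^1$ form the group $\Ham(M,\omega)$, and the \emph{Hofer norm}
$\|\phi\|$ is the infimum of $\osc H$ over all $H$ with $\phi_H^1=\phi$. By
theorems of Hofer \cite{Ho} and Lalonde--McDuff \cite{LM}, the formula
$\|\phi^{-1}\psi\|$ defines a metric on $\Ham(M,\omega)$. Floer theory
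supplies a second norm, the \emph{spectral norm} $\gamma$ of Schwarz
\cite{Sc} and Oh \cite{Oh05b}, which satisfies $\gamma(\phi)\leq\|\phi\|$. We
take it with rational coefficients; its definition is recalled in Section
\ref{floer}.

Any Hamiltonian that generates $\phi$ certifies an upper bound for $\|\phi\|$,
and much of Hofer geometry is a search for invariants that certify lower
bounds. One may ask whether the two kinds of bounds can always be made to
meet: \emph{is there an algorithm which, given $H$, approximates
$\|\phi_H^1\|$ to any prescribed accuracy?} We show that in general there is
not, even if the manifold is fixed and $H$ is independent of time.

\begin{theorem}\label{main}
Let $K\subset\N$ be a computably enumerable set. Let $M$ be either
\begin{itemize}
\item[(A)] $\Sigma\times\Sigma\times\T^{2d}\times S^2$, where $d\geq2$ and
$\Sigma$ is a closed oriented surface of sufficiently large genus, or
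\item[(B)] $\T^{2N}\times S^2$, where $N$ is sufficiently large,
\end{itemize}
with a product of area forms in which $S^2$ has area $1$. There is a
computable sequence of autonomous Hamiltonians $H_k\co M\to\R$, all with
$\osc H_k=4/3$, such that
\[
\|\phi^1_{H_k}\|=\gamma(\phi^1_{H_k})=
\begin{cases}1&\text{if }k\in K,\\ 4/3&\text{if }k\notin K.\end{cases}
\]
\end{theorem}

The proof is completed in Section \ref{shortpaths}. Here $\T^j=\R^j/\Z^j$,
and the meaning of ``sufficiently large'' depends only on $K$. Case (A) covers
every even dimension starting from ten.

The sequence is computable in the following concrete sense. Write
$M=B\times S^2$, with $S^2$ the unit sphere in $\R^3$. There are smooth maps
$q\co B\to\T^m$, $f\co\T^m\to\R$ and $\nu\co\T^2\to S^2$, none of which
depends on $k$, such that
\begin{equation}\label{Hk}
H_k(b,s)=\tfrac12\,f(q(b))\,\bigl\langle\nu(\Lambda_kq(b)),s\bigr\rangle,
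\end{equation}
where $k\mapsto\Lambda_k$ is a computable sequence of $2\times m$ integer
matrices. If we take $K$ to be the halting set, it follows that no algorithm
can tell from the matrix $\Lambda_k$ whether the path
$\{\phi^t_{H_k}\}_{0\leq t\leq 1}$ is a shortest path between its endpoints.

In case (B) there is also a standard class of Hamiltonians that can be given
to a computer as finite expressions. Let $\mathcal P$ be the $\Q$-algebra of
functions on $\T^{2N}\times S^2$ generated by the three coordinates of $s$ and
by $\cos2\pi\theta_i$ and $\sin2\pi\theta_i$, where the $\theta_i$ are the
coordinates of the torus.

\begin{cor}\label{poly}
For all sufficiently large $N$, the following hold on $\T^{2N}\times S^2$.
\begin{itemize}
\item[(i)] No algorithm, given $H\in\mathcal P$, returns a rational number
within $1/7$ of $\|\phi_H^1\|$.
\item[(ii)] Let $\iota_1,\iota_2,\ldots\co\mathcal P\to\R$ satisfy
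$\iota_i(H)\leq\|\phi^1_H\|$, and suppose that an algorithm approximates
$\iota_i(H)$ to any prescribed accuracy when given $i$ and $H$. Then for every
$\eta>0$ there is $H\in\mathcal P$ with
\[
\sup_i\iota_i(H)\leq1+\eta\qquad\text{and}\qquad
\|\phi^1_H\|\geq\tfrac43-\eta.
\]
\end{itemize}
Both statements remain true with $\gamma$ in place of the Hofer norm.
\end{cor}

\subsection{Earlier work}

The closest result on this question that we know of points in the positive
direction. Haim-Kislev and Karin \cite{HK} give an algorithm that approximates
the generating function barcode of a compactly supported Hamiltonian
diffeomorphism of $\R^{2n}$. Corollary \ref{poly} (ii) shows that on some
closed manifolds no uniformly computable list of lower bounds, whether they
come from barcodes or from elsewhere, will determine the Hofer norm. There are
also sufficient conditions for a path to minimize length, in its homotopy
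class \cite{MSl}, \cite{Oh05b} or among all paths \cite{M02}. By Theorem
\ref{main}, no decidable condition can be both necessary and sufficient for
minimality among all paths.

Undecidability has appeared in symplectic topology in other forms. Seidel
\cite{Se08} and McLean \cite{McL} prove that certain recognition problems for
Liouville manifolds are unsolvable; there the manifold is the input. Reeb
flows can simulate Turing machines \cite{CMPP}, \cite{CGM}; there the
undecidable questions concern orbits over unbounded times. In Theorem
\ref{main} the manifold and the time interval are fixed, and the quantity to
be computed is a Lipschitz function of $H$ in the uniform norm. The word
problem plays no part, as case (B) shows. For another numerical invariant, the
Ekeland--Hofer--Zehnder capacity of a polytope, Leipold and Vallentin
\cite{LV} prove NP-hardness.

Our argument depends on noncontractible loops in $\Ham(M,\omega)$. It does not
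decide whether the Hofer norm is computable on $\R^{2n}$, on aspherical
manifolds, or in dimensions below ten, nor whether the pseudonorm on the
universal cover of $\Ham(M,\omega)$ is computable.

\subsection{Loops and quadratic equations}

The Hamiltonian \eqref{Hk} rotates each sphere $\{b\}\times S^2$ through
$f(q(b))$ turns, about an axis that depends on $b$. A rotation through $4/3$
of a turn is also a rotation through $2/3$ of a turn about the opposite axis,
and a rotation through one full turn can be performed about any axis at all.
So the flow can be shortened if there is a new field of axes which is opposite
to the old one where $f>1$ and equal to it where $f<1$. This is an extension
problem for maps to $S^2$. Such problems encode quadratic Diophantine
equations, because the pullback $y$ of the generator of $H^2(S^2;\Z)$
satisfies $y^2=0$. This is the mechanism by which \v{C}adek, Kr\v{c}\'al,
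Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{CKMVW} prove that the extension
problem is undecidable, and by which Franek and Kr\v{c}\'al \cite{FK} deduce
that robust solvability of equations is undecidable.

The main point is the converse, in which the competing path is arbitrary and
need not preserve the spheres. It differs from the original flow by a loop,
and this loop has a Seidel class \cite{Se97}, which is a unit in integral
quantum cohomology. Seidel classes have long been used to bound the lengths of
loops; see \cite{M02}. We show that if the competing path has length less than
$4/3$, then the filtration on Floer homology forces the relevant class to have
the form $h+y$, where $h$ generates $H^2(S^2;\Z)$ and $y\in H^2(B;\Z)$. It
also forces $y^2=0$, and it prescribes the periods of $y$ on the surfaces
where the new axes would have been prescribed. These conditions on $y$ are the
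Diophantine system.

\subsection{Outline of the paper}

Section \ref{rot} describes the flows that we use. Section \ref{constr}
states a normal form for Diophantine equations, builds the Hamiltonians $H_k$
from it, and shortens their flows when $k\in K$. Section \ref{floer} contains
the lower bound and the proofs of Theorem \ref{main} and Corollary \ref{poly}.
The proof of the normal form is elementary algebra and is postponed to Section
\ref{dioph}.

\section{Fiberwise rotations}\label{rot}

Give $S^2\subset\R^3$ the rotation-invariant area form of total area $1$. For
$V\in\R^3$, the flow of the function $s\mapsto\frac12\langle V,s\rangle$
rotates $S^2$ about $V$ at the rate of $|V|$ turns per unit time. We will let
$V$ depend on a set of commuting coordinates on another manifold.

Fix an integer $g\geq2$. In case (A) let $\Sigma$ be a surface of genus $g+1$,
and in case (B) let $\Sigma=\T^{2g+2}$. We choose a smooth map
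\[
q_\Sigma=(q_0,\ldots,q_g)\co\Sigma\to\T^{g+1}
\]
as follows. In case (B), take one coordinate from each factor $\T^2$. In case
(A), take $g+1$ disjoint closed annuli whose union has connected complement,
with coordinates $(\rho,\theta)$ in which the area form is a constant multiple
of $d\rho\wedge d\theta$. Let $q_i$ vanish outside the $i$th annulus, and
inside it let $q_i$ be a function of $\rho$ that winds once around $\R/\Z$.

In either case there are a point $*\in q_\Sigma^{-1}(0)$ and smooth loops
$\beta_0,\ldots,\beta_g$ based at $*$ such that $q_\Sigma\circ\beta_i$ is a
map of degree one onto the $i$th coordinate circle. We parametrize these loops
to be constant near their endpoints, so that their concatenations are smooth.

Let $d\geq2$, and let $(x_i,p_i)$ be the coordinates on the $i$th factor of
$\T^{2d}=(\T^2)^d$. We regard the $(x_1,x_2)$-torus $\T^2$ as a subgroup of
$\T^{2d}$. Put
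\[
B=\Sigma\times\Sigma\times\T^{2d},\qquad M=B\times S^2,\qquad
q=q_\Sigma\times q_\Sigma\times(x_1,x_2)\co B\to\T^m,
\]
where $m=2g+4$. The coordinates on $\T^m$ will be called
$(u_0,\ldots,u_g,v_0,\ldots,v_g,x_1,x_2)$. Functions on $\T^m$ are also
regarded as functions on $B$ and on $M$, by composition with $q$.

Let $X_1,\ldots,X_m$ be the symplectic vector fields on $B$ generated by the
circle-valued components of $q$. They have two properties:
\begin{itemize}
\item[(Q1)] They preserve $q$, and hence commute with one another.
\item[(Q2)] For all constants $c_i\in\R$, every contractible closed orbit of
$\sum c_iX_i$ is constant.
\end{itemize}
Indeed, on a torus factor the flow in (Q2) is linear, and on a surface factor
a nonconstant orbit goes around one of the nonseparating annuli.

For smooth maps $W\co\T^m\to\R$ and $V\co\T^m\to\R^3$, consider the
Hamiltonian
\begin{equation}\label{WV}
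L(b,s)=W(q(b))+\tfrac12\langle V(q(b)),s\rangle .
\end{equation}
Along an orbit $(b(t),s(t))$ of $L$ we have
\begin{equation}\label{motion}
\dot b=\sum_i\Bigl(\partial_iW(q(b))+
\tfrac12\langle\partial_iV(q(b)),s\rangle\Bigr)X_i(b).
\end{equation}
So $q(b(t))$ is constant by (Q1), and $s(t)$ rotates about $V(q(b))$ at the
rate of $|V(q(b))|$ turns per unit time.

\begin{lemma}\label{slow}
If $|V|<1$ everywhere, then all contractible $1$-periodic orbits of the
Hamiltonian \eqref{WV} are constant.
\end{lemma}

\begin{proof}
In unit time $s(t)$ makes less than one turn, so it is constant along a
$1$-periodic orbit. The coefficients in \eqref{motion} are then constant, and
(Q2) applies.
\end{proof}

For a smooth map $n\co\T^m\to S^2$, define
\[
\mu_n(b,s)=\tfrac12\langle n(q(b)),s\rangle .
\]
We write $\tilde\phi_H$ for the class of the path
$\{\phi_H^t\}_{0\leq t\leq1}$ in the universal cover
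$\widetilde{\Ham}(M,\omega)$.

\begin{lemma}\label{circle}
The function $\mu_n$ generates a circle action on $M$, which has a fixed point
where the sum of the weights is $\pm1$. If $\ell_n\in\pi_1(\Ham(M,\omega))$ is
the class of this action, then for every smooth $F\co\T^m\to\R$ we have
\[
\tilde\phi_{F\mu_n}=\ell_n\,\tilde\phi_{(F-1)\mu_n}.
\]
\end{lemma}

\begin{proof}
Along an orbit of $\mu_n$, the point $s(t)$ makes one full turn about $n$, and
its average over $t\in[0,1]$ is a multiple of $n$. Since
$\langle\partial_in,n\rangle=0$, each coefficient in \eqref{motion} has
integral zero. The fields $X_i$ commute, so $b(1)=b(0)$.

The maximum set $\{s=n(q(b))\}$ is a fixed submanifold of codimension two. At
each of its points the linearized action on the normal space is the rotation
of $T_sS^2$ through one turn, which gives the statement about weights.
Finally, $\mu_n$ Poisson commutes with $(F-1)\mu_n$, because its flow
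preserves $q$. The flow of their sum $F\mu_n$ is therefore the composition of
their flows.
\end{proof}

\section{Hamiltonians from matrices of rank two}\label{constr}

\begin{dfn}
An integral linear form on the space of $g\times g$ matrices is \emph{thin} if
it involves only the entries of one row, or only the entries of one column. An
integer $g\times g$ matrix $A$ is \emph{reduced} if it has rank two and its
upper left $2\times2$ block is the identity.
\end{dfn}

A matrix whose upper left $2\times 2$ block is the identity has rank two
exactly when
\begin{equation}\label{ranktwo}
A_{ij}=A_{i1}A_{1j}+A_{i2}A_{2j}\qquad(1\leq i,j\leq g).
\end{equation}
The following proposition is proved in Section \ref{dioph}.

\begin{prop}\label{normal}
Let $K\subset\N$ be computably enumerable. For every sufficiently large $g$
there are thin forms $\lambda_1,\ldots,\lambda_r$ and a computable sequence of
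reduced $g\times g$ matrices $A_k$ such that the system
\begin{equation}\label{system}
\lambda_l(A)=\lambda_l(A_k)\quad(1\leq l<r),\qquad
\lambda_r(A)=-\lambda_r(A_k)
\end{equation}
has a reduced solution $A$ if $k\in K$, and has no integer solution of rank at
most two if $k\notin K$.
\end{prop}

Fix these data, and use this value of $g$ in the construction of Section
\ref{rot}.

\subsection{Cohomology classes of square zero}

For $y\in H^2(B;\Z)$, define an integer $e(y)$ and a $g\times g$ integer
matrix $A(y)$ by
\[
e(y)=\bigl\langle y,[*\times*\times\T^2]\bigr\rangle,\qquad
A(y)_{ij}=\bigl\langle y,[\beta_i\times\beta_j\times0]\bigr\rangle
\quad(1\leq i,j\leq g).
\]
The loop $\beta_0$ is not used here.

\begin{lemma}\label{pfaff}
If $y^2=0$ and $e(y)=1$, then $A(y)$ has rank at most two.
\end{lemma}

\begin{proof}
Pull $y$ back to the four-torus $\beta_i\times\beta_j\times\T^2$, with
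coordinates $(\tau_1,\tau_2,x_1,x_2)$. The result is the class of
\[
A(y)_{ij}\,d\tau_1\wedge d\tau_2+dx_1\wedge dx_2
+d\tau_1\wedge(\xi_i\,dx_1+\xi_i'\,dx_2)
+d\tau_2\wedge(\zeta_j\,dx_1+\zeta_j'\,dx_2).
\]
The periods $\xi_i,\xi'_i$ do not depend on $j$, and the periods
$\zeta_j,\zeta_j'$ do not depend on $i$. This class has square zero precisely
when $A(y)_{ij}=\xi_i\zeta_j'-\xi_i'\zeta_j$.
\end{proof}

Conversely, reduced matrices come from maps to the sphere. Let $h$ be the
positive generator of $H^2(S^2;\Z)$, and fix a smooth map $\nu\co\T^2\to S^2$
of degree one. Given a reduced matrix $A$, let $\Lambda_A\co\T^m\to\T^2$ be
the homomorphism with components
\[
x_1+\sum_{i=1}^gA_{i1}u_i-\sum_{j=1}^gA_{2j}v_j,\qquad
x_2+\sum_{i=1}^gA_{i2}u_i+\sum_{j=1}^gA_{1j}v_j .
\]
Put $n_A=\nu\circ\Lambda_A$ and $y_A=(n_A\circ q)^*h$. The class $y_A$ is
represented by the wedge product of the differentials of these two components.
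Hence \eqref{ranktwo} gives
\begin{equation}\label{yA}
e(y_A)=1,\qquad A(y_A)=A.
\end{equation}

\subsection{The Hamiltonians}\label{hams}

We represent each form $\lambda_l$ by a torus in $B$. Choose smooth embeddings
$w_1,\ldots,w_r\co S^1\to\T^2$ whose images are disjoint contractible circles.
If $\lambda_l(A)=\sum_jc_jA_{ij}$ involves only row $i$, let $\beta$ be the
concatenation $\beta_1^{c_1}\cdots\beta_g^{c_g}$ and define
$\sigma_l\co S^1\times S^1\to B$ by
\[
\sigma_l(\tau_1,\tau_2)=\bigl(\beta_i(\tau_1),\beta(\tau_2),w_l(\tau_2)\bigr).
\]
Otherwise $\lambda_l(A)=\sum_ic_iA_{ij}$ involves only column $j$. We then
define $\beta$ in the same way and put
$\sigma_l(\tau_1,\tau_2)=(\beta(\tau_1),\beta_j(\tau_2),w_l(\tau_1))$. Because
$w_l$ is contractible,
\begin{equation}\label{periods}
\langle y,[\sigma_l]\rangle=\lambda_l(A(y))\qquad\text{for all }y\in H^2(B;\Z).
\end{equation}

The image $Z_l$ of $q\circ\sigma_l$ is a smoothly embedded torus in $\T^m$. In
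the row case, for example, it is the product of the $u_i$-circle with the
curve $(q_\Sigma\circ\beta,w_l)$, which is embedded because $w_l$ is. Orient
$Z_l$ so that $q\circ\sigma_l$ has degree one onto it. The tori
$Z_1,\ldots,Z_r$ are disjoint, and all of them lie in $\{u_0=0\}$. We add one
more torus,
\[
Z_0=\{(\tfrac12,0,\ldots,0)\}\times\T^2\subset\T^{2g+2}\times\T^2=\T^m .
\]

Choose disjoint closed tubular neighborhoods $N_0,\ldots,N_r$ of these tori,
with $N_0=D\times\T^2$ for a small ball $D$. Choose a smooth function
$f\co\T^m\to\R$ such that $f-1$ is supported in the union of the interiors of
the $N_l$, and such that:
\begin{itemize}
\item on $N_0$ it depends only on the point of $D$, takes values in
$[-\frac13,1]$, and equals $-\frac13$ on $Z_0$;
\item on $N_l$, for $1\leq l<r$, it takes values in $[\frac23,1]$ and equals
$\frac23$ on $Z_l$;
\item on $N_r$ it takes values in $[1,\frac43]$ and equals $\frac43$ on $Z_r$.
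\end{itemize}
The loop $\tau\mapsto(q_\Sigma(\beta_0(\tau)),0)$ passes through the center of
$D$ and also leaves $D$. The intermediate value theorem therefore gives the
following fact.
\begin{itemize}
\item[(F)] For each $a\in[-\frac13,1]$ there is a torus
$\beta_0(\tau)\times*\times\T^2\subset B$ on which $f$ is identically $a$.
\end{itemize}
Every class $y\in H^2(B;\Z)$ has period $e(y)$ on each of these tori.

Finally, put $\Lambda_k=\Lambda_{A_k}$, $n_k=n_{A_k}$, $y_k=y_{A_k}$, and
\[
H_k=f\mu_{n_k}.
\]
This is the Hamiltonian \eqref{Hk}. The maximum of $|f|$ on $B$ is $4/3$, so
$\osc H_k=4/3$.

\begin{prop}\label{upper}
If $k\in K$, then $\phi^1_{H_k}$ is the time-one map of an autonomous
Hamiltonian of oscillation at most $1$.
\end{prop}

\begin{proof}
Let $A$ be a reduced solution of \eqref{system}. By \eqref{yA} and
\eqref{periods}, the maps $n_A$ and $n_k$ have equal degrees on
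$Z_0,\ldots,Z_{r-1}$ and opposite degrees on $Z_r$. Maps from a torus to $S^2$
are classified up to homotopy by their degree, and the antipodal map of $S^2$
has degree $-1$. So $n_A$ is homotopic to $n_k$ on $N_0,\ldots,N_{r-1}$, and
to $-n_k$ on $N_r$. By the homotopy extension property, some continuous map
$\T^m\to S^2$ equals $n_k$ on $N_0,\ldots,N_{r-1}$ and equals $-n_k$ on $N_r$.
Approximate it by a smooth map $n\co\T^m\to S^2$ without changing it on the
support of $f-1$.

Define $f'=2-f$ on $N_r$ and $f'=f$ elsewhere. Then $f'$ is smooth,
$|f'|\leq1$, and
\[
(f'-1)\mu_n=(f-1)\mu_{n_k}.
\]
By Lemma \ref{circle}, the time-one map of the left side is that of $f'\mu_n$,
and the time-one map of the right side is that of $H_k$. Since
$\osc(f'\mu_n)\leq1$, this proves the proposition.
\end{proof}

\section{Spectral invariants and the lower bound}\label{floer}

\subsection{Properties of spectral invariants}

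Since $\pi_2(B)=0$, the group $\pi_2(M)$ is generated by the sphere factor,
which has area $1$ and Chern number $2$. So $M$ is spherically monotone, and
the theory that we need does not require virtual techniques. The cohomology of
$M$ is torsion free. Its integral quantum cohomology is
$QH(M;\Z)=H^*(M;\Z)[T,T^{-1}]$, with $\deg T=4$, and the quantum K\"unneth
formula \cite[Section 11.1]{MS} identifies this ring as
\begin{equation}\label{QH}
QH(M;\Z)=H^*(B;\Z)\otimes\Z[h,T,T^{-1}]/(h^2-T).
\end{equation}

For $0\neq a\in QH(M;\Z)\otimes\Q$ and a Hamiltonian $H$, let $c(a;H)$ be the
spectral invariant, that is, the least action level at which $a$ is
represented in the rational Floer complex of $H$. Its Morse-theoretic
counterpart, for $0\neq a\in H^*(M;\Q)$ and a continuous function
$L\co M\to\R$, is
\[
c_{LS}(a;L)=\inf\{\rho\in\R\mid a\text{ restricts to zero on }\{L>\rho\}\}.
\]
This is $1$-Lipschitz in $L$ for the uniform norm. For any singular cycle $Z$
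in $M$,
\begin{equation}\label{cycle}
\langle a,[Z]\rangle\neq0\quad\Longrightarrow\quad c_{LS}(a;L)\geq\min_ZL .
\end{equation}

We use the following standard properties; see \cite{Sc}, \cite{Oh05a},
\cite[Section 12.4]{MS} and \cite[Section 6]{GG}.
\begin{itemize}
\item[(S1)] We have $c(\alpha T^ia;H)=c(a;H)-i$ for $\alpha\in\Q^\times$, and
$c(a+a';H)\leq\max\{c(a;H),c(a';H)\}$. For $a\in H^*(M;\Q)$ we have
$c(a;0)=0$.
\item[(S2)] We have $c(a;H)-c(a;G)\leq\int_0^1\max_M(H-G)\,dt$. In particular
$c(a;\cdot)$ is monotone, and it extends continuously to continuous
Hamiltonians.
\item[(S3)] For smooth $H$, the number $c(a;H)$ is the action of a capped
contractible $1$-periodic orbit. Thus, if $H$ is autonomous and all these
orbits are constant, $c(a;H)$ differs by an integer from a critical value of
$H$.
\item[(S4)] If $L$ is a Morse function and $a\in H^*(M;\Q)$ is homogeneous,
then $c(a;\tau L)=\tau c_{LS}(a;L)$ for all sufficiently small $\tau>0$.
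\item[(S5)] If $H(t,\cdot)$ has mean zero for all $t$, then $c(a;H)$ depends
only on $\tilde\phi_H$. We denote it by $c(a;\tilde\phi_H)$.
\end{itemize}
The spectral norm is defined by
\[
\tilde\gamma(\tilde\psi)=c(1;\tilde\psi)+c(1;\tilde\psi^{-1}),\qquad
\gamma(\phi)=\inf\{\tilde\gamma(\tilde\psi)\mid
\tilde\psi\text{ is a lift of }\phi\}.
\]
By (S1) and (S2), $\gamma(\phi)\leq\|\phi\|$.

We also need the Seidel representation \cite{Se97}, \cite{LMP},
\cite[Sections 11.4 and 12.5]{MS}. It assigns to each
$\ell\in\pi_1(\Ham(M,\omega))$ a homogeneous unit $S_\ell$ of $QH(M;\Z)$ of
even degree, which we consider up to multiplication by $\pm T^i$. It has the
following properties.
\begin{itemize}
\item[(S6)] Up to such factors, $S_{\ell\ell'}=S_\ell S_{\ell'}$.
\item[(S7)] For each choice of $S_\ell$ there is $\kappa\in\R$ such that
$c(a;\ell\tilde\psi)=c(S_\ell a;\tilde\psi)+\kappa$ for all $a$ and
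$\tilde\psi$; see also \cite[Section 2.2]{M10}.
\item[(S8)] If $\ell$ is a circle action, and the weights at one of its fixed
points have sum $w$, then $\deg S_\ell\equiv2w\pmod4$; see \cite{MT}.
\end{itemize}
It is essential for us that both $S_\ell$ and its inverse are \emph{integral}.
This holds because, on a spherically monotone manifold, the coefficients of
$S_\ell$ and $S_{\ell^{-1}}$ are signed counts of finitely many
pseudoholomorphic sections of the associated fibrations over the sphere. In
these terms (S8) is a dimension count. The section defined by the fixed point
has vertical Chern number $\pm w$, and any other section differs from it by a
spherical class of $M$, whose Chern number is even.

\subsection{Hamiltonians of small oscillation}

The next lemma compares Floer and Morse theory by shrinking a Hamiltonian that
has no nonconstant contractible orbits. This method is used in \cite{Oh05b},
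and for the boundary depth in \cite[Section 5.2]{U}.

\begin{lemma}\label{morse}
Let $L$ have the form \eqref{WV}, with $W$ and $V$ continuous, $|V|<1$, and
$\osc L<1$. Let $a=\sum_{i=0}^Ia_iT^{-i}$ be homogeneous, with
$a_i\in H^*(M;\Q)$ and $a_I\neq0$. Then
\[
c(a;L)=I+c_{LS}(a_I;L).
\]
\end{lemma}

\begin{proof}
By (S1) and (S2), if $a_i\neq0$ then $c(a_iT^{-i};L)$ lies in
$[i+\min L,i+\max L]$. These intervals are disjoint. The inequality in (S1) is
an equality whenever the two numbers on its right side differ, so
$c(a;L)=I+c(a_I;L)$. It remains to treat $a\in H^*(M;\Q)$. By continuity we
may also assume that $W$ and $V$ are smooth.

For $0<\tau\leq1$, Lemma \ref{slow} and (S3) show that $c(a;\tau L)$ differs
by an integer from a critical value of $\tau L$. Both numbers lie in
$[\tau\min L,\tau\max L]$, which has length less than $1$, so they are equal.
Thus the continuous function $\tau\mapsto c(a;\tau L)/\tau$ takes values in
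the set of critical values of $L$. By Sard's theorem it is constant.

Now let $L'$ be a Morse function with $|L-L'|\leq\eta$. For small $\tau$,
(S2) and (S4) give
\[
|c(a;L)-c_{LS}(a;L')|=\tau^{-1}|c(a;\tau L)-c(a;\tau L')|\leq\eta .
\]
Hence $|c(a;L)-c_{LS}(a;L)|\leq2\eta$, and $\eta>0$ is arbitrary.
\end{proof}

\subsection{Short paths give solutions}\label{shortpaths}

\begin{theorem}\label{lower}
Let $\tilde\psi$ be any lift of $\phi^1_{H_k}$ to
$\widetilde{\Ham}(M,\omega)$. Then $\tilde\gamma(\tilde\psi)\geq1$. If
$\tilde\gamma(\tilde\psi)<4/3$, then the system \eqref{system} has an integer
solution of rank at most two.
\end{theorem}

\begin{proof}
Write $\mu=\mu_{n_k}$. For $j\in\{0,1\}$ put $G_j=(f-j)\mu$, so that
$G_0=H_k$. Both Hamiltonians have mean zero, and by Lemma \ref{circle} they
have the same time-one map.

\emph{Step 1: a Seidel class of degree two.} Define loops
$\ell^{(0)},\ell^{(1)}$ by $\tilde\psi=\ell^{(j)}\tilde\phi_{G_j}$. Lemma
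\ref{circle} gives $\ell^{(1)}=\ell^{(0)}\ell_{n_k}$. By that lemma, (S6) and
(S8), the degrees of the Seidel classes of $\ell^{(0)}$ and $\ell^{(1)}$
differ by $2$ modulo $4$. Fix the value of $j$ for which the degree is $2$
modulo $4$, and write $\ell=\ell^{(j)}$. After multiplying by a power of $T$,
we may take $S=S_\ell$ to have degree $2$. Then $S'=TS^{-1}$ is also an
integral class of degree $2$.

The group $\pi_1(\Ham(M,\omega))$ is central in the universal cover, so
$\tilde\phi_{-G_j}=\tilde\phi_{G_j}^{-1}=\ell\tilde\psi^{-1}$. Two
applications of (S7) give
\[
c(1;\tilde\psi)=c(S;G_j)+\kappa,\qquad
c(S^{-1};-G_j)=c(1;\tilde\psi^{-1})+\kappa .
\]
The constant $\kappa$ cancels, and by (S1) we obtain
\begin{equation}\label{split}
\tilde\gamma(\tilde\psi)=1+c(S;G_j)+c(S';-G_j).
\end{equation}

For degree reasons we can write
\[
S=\alpha h+y+\sum_{i\geq1}a_iT^{-i},\qquad
S'=\alpha' h+y'+\sum_{i\geq1}a_i'T^{-i},
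\]
with $\alpha,\alpha'\in\Z$, $y,y'\in H^2(B;\Z)$ and
$a_i,a_i'\in H^{4i+2}(M;\Z)$. The classes $y,y',a_i,a_i'$ all lie in the ideal
of \eqref{QH} generated by $H^{>0}(B;\Z)$. Reducing the equation $SS'=T$
modulo this ideal gives $\alpha\alpha'=1$. Changing the signs of $S$ and $S'$
if necessary, we assume that $\alpha=\alpha'=1$.

\emph{Step 2: the square-zero condition.} Define continuous functions
\[
\theta=\max\bigl\{-\tfrac13,\min\{f-j,\tfrac13\}\bigr\},\qquad
L_\pm=-\tfrac12|f-j-\theta|\pm\theta\mu .
\]
Since $|\mu|\leq\frac12$, we have $L_\pm\leq\pm G_j$. Since
$|f-j|\leq\frac43$, we have $|f-j-\theta|\leq1$, and therefore
\[
-\tfrac23\leq L_\pm\leq\tfrac16 .
\]
So Lemma \ref{morse} applies to $L_\pm$. By \eqref{split} and monotonicity,
\begin{equation}\label{est}
\tilde\gamma(\tilde\psi)\geq1+c(S;L_+)+c(S';L_-).
\end{equation}

If some $a_i$ is nonzero, Lemma \ref{morse} gives
$c(S;L_+)\geq1-\frac23=\frac13$. If all $a_i$ vanish, it gives
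$c(S;L_+)=c_{LS}(h+y;L_+)$. This number is nonnegative by \eqref{cycle}: by
(F) there is a point $b\in B$ where $f=j$, the function $L_+$ vanishes on
$\{b\}\times S^2$, and $h+y$ has period $1$ on this sphere. The same two
estimates hold for $c(S';L_-)$. In particular $\tilde\gamma(\tilde\psi)\geq1$.

Assume from now on that $\tilde\gamma(\tilde\psi)<4/3$. Then \eqref{est}
forces all $a_i$ and $a_i'$ to vanish. In the ring \eqref{QH} we get
\[
T=(h+y)(h+y')=T+(y+y')h+yy',
\]
so that
\begin{equation}\label{sqzero}
y'=-y\qquad\text{and}\qquad y^2=0 .
\end{equation}
Moreover, one of the two spectral invariants in \eqref{est} is smaller than
$1/6$. That is, for some sign $\ep=\pm1$,
\begin{equation}\label{sixth}
c_{LS}(h+\ep y;L_\ep)<\tfrac16 .
\end{equation}

\emph{Step 3: the periods of $y$.} Let $\delta=\pm1$, and let $\sigma$ be a
map from an oriented torus to $B$ along which $f$ is identically $j+\delta/3$.
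We claim that
\begin{equation}\label{forced}
\langle y,[\sigma]\rangle=-\delta\,\langle y_k,[\sigma]\rangle .
\end{equation}
To see this, lift $\sigma$ to the map
$\hat\sigma=(\sigma,\ep\delta\,n_k\circ q\circ\sigma)$ into $B\times S^2$.
Along $\hat\sigma$ we have $\theta=f-j=\delta/3$ and $\mu=\ep\delta/2$, so
$L_\ep=1/6$. By \eqref{cycle} and \eqref{sixth}, the class $h+\ep y$ vanishes
on $[\hat\sigma]$. Since $y_k=(n_k\circ q)^*h$ and the antipodal map has
degree $-1$, this says that
\[
\ep\delta\,\langle y_k,[\sigma]\rangle+\ep\,\langle y,[\sigma]\rangle=0,
\]
which is \eqref{forced}.

Suppose that $j=0$. Apply \eqref{forced} to the tori given by (F) at the
levels $1/3$ and $-1/3$. As $e(y_k)=1$, the first gives $e(y)=-1$ and the
second gives $e(y)=1$. This is impossible, so $j=1$.

The torus given by (F) at the level $2/3$ now yields $e(y)=1$. By
\eqref{sqzero} and Lemma \ref{pfaff}, the integer matrix $A(y)$ has rank at
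most two. Finally, apply \eqref{forced} to $\sigma_1,\ldots,\sigma_{r-1}$ with
$\delta=-1$, and to $\sigma_r$ with $\delta=1$. By \eqref{yA} and
\eqref{periods}, the resulting equations say that $A(y)$ solves
\eqref{system}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $g$ and $d$ vary, the manifolds of Section \ref{rot} include all those in
the statement. Use the Hamiltonians $H_k$ of Section \ref{hams}. The matrices
$\Lambda_k$ form a computable sequence because the $A_k$ do.

If $k\in K$, then Theorem \ref{lower} and Proposition \ref{upper} give
\[
1\leq\gamma(\phi^1_{H_k})\leq\|\phi^1_{H_k}\|\leq1 .
\]
If $k\notin K$, then Proposition \ref{normal} and Theorem \ref{lower} give
\[
\tfrac43\leq\gamma(\phi^1_{H_k})\leq\|\phi^1_{H_k}\|\leq\osc H_k=\tfrac43 .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
Apply case (B) of Theorem \ref{main} with $K$ the halting set, and let
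$\eta>0$. Approximate $f$ and the three components of $\nu$ uniformly by
trigonometric polynomials with rational coefficients, and substitute these
into \eqref{Hk}. In case (B) the map $q$ is a coordinate projection, so the
result is a computable sequence $\hat H_k\in\mathcal P$. The approximations
are chosen once, independently of $k$, and if they are close enough then
$\osc(\hat H_k-H_k)\leq\eta$ for all $k$. It follows that
\[
\|\phi^1_{\hat H_k}\|\leq1+\eta\quad(k\in K),\qquad
\|\phi^1_{\hat H_k}\|\geq\tfrac43-\eta\quad(k\notin K).
\]

If $\eta<1/42$, an algorithm as in (i) would decide membership in $K$: one
would compare its output for $\hat H_k$ with $7/6$. This proves (i).

For (ii), the set of $k$ such that $\iota_i(\hat H_k)>1+\eta$ for some $i$ is
computably enumerable and disjoint from $K$. The complement of $K$ is not
computably enumerable, so some $k\notin K$ lies outside this set. Take
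$H=\hat H_k$.

The same arguments apply to $\gamma$, since it is a norm bounded above by the
Hofer norm.
\end{proof}

\section{Diophantine equations and thin forms}\label{dioph}

It remains to establish the normal form used in Section \ref{constr}.

\begin{proof}[Proof of Proposition \ref{normal}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, there is
an integer polynomial $P(z,\xi)$, where $\xi$ is a tuple of variables, such
that $k\in K$ if and only if $P(k,\xi)=0$ has an integer solution. Consider
the equation
\begin{equation}\label{switch}
(1-w)P(z,\xi)=0 .
\end{equation}
It always has the solution $(z,w,\xi)=(k,1,0)$. It has an integer solution
with $(z,w)=(k,-1)$ if and only if $k\in K$.

Introduce a new unknown for the constant $1$ and for each intermediate result
in the evaluation of the left side of \eqref{switch}. This turns
\eqref{switch} into an equivalent finite system $\mathcal E$ in unknowns
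$z_3,\ldots,z_p$, in which each equation either is linear with integer
coefficients or has the form $z_az_b=z_c$. We number the unknowns so that
$z_3=1$ is one of the linear equations, $z_4=z$ and $z_5=w$. To each product
equation assign two indices $j,j'>p$, with all of these indices distinct. Let
$g$ be at least as large as every index used.

Impose the following equations on a $g\times g$ integer matrix $A$:
\begin{itemize}
\item[(a)] $A_{11}=1$, $A_{22}=1$, $A_{12}=0$ and $A_{21}=0$.
\item[(b)] $A_{i2}=1$, $A_{1i}=-1$ and $A_{ii}=0$, for $3\leq i\leq p$.
\item[(c)] The linear equations of $\mathcal E$, with $A_{i1}$ in place of
$z_i$.
\item[(d)] For each equation $z_az_b=z_c$, with its indices $j,j'$,
\begin{gather*}
A_{2j}+A_{2c}=0,\qquad A_{2j'}+A_{2b}=0,\qquad A_{1j}-A_{1j'}=0,\\
A_{3j'}=0,\qquad A_{aj}=0 .
\end{gather*}
\end{itemize}
Each of these sets a thin form equal to a constant. We claim that integers
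$z_3,\ldots,z_p$ solve $\mathcal E$ if and only if there is an integer matrix
$A$ of rank at most two that satisfies (a)--(d) and has $A_{i1}=z_i$ for
$3\leq i\leq p$.

Suppose that $A$ is such a matrix. By (a) it is reduced, so \eqref{ranktwo}
holds. By (b), we have $0=A_{ii}=-z_i+A_{2i}$ for $3\leq i\leq p$. The first
two equations of (d) then read $A_{2j}=-z_c$ and $A_{2j'}=-z_b$. Since
$z_3=1$, we have $0=A_{3j'}=A_{1j'}-z_b$, and so $A_{1j}=A_{1j'}=z_b$. The
last equation of (d) becomes
\[
0=A_{aj}=z_az_b-z_c .
\]
Together with (c), this shows that the $z_i$ solve $\mathcal E$.

Conversely, given a solution of $\mathcal E$, define the upper left block of
$A$ by (a). For $3\leq i\leq p$ put
\[
(A_{i1},A_{i2})=(z_i,1),\qquad (A_{1i},A_{2i})=(-1,z_i),
\]
and for each product equation put
\[
(A_{1j},A_{2j})=(z_b,-z_c),\qquad (A_{1j'},A_{2j'})=(z_b,-z_b).
\]
Set the other entries of the first two rows and columns equal to zero, and
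define the remaining entries by \eqref{ranktwo}. The resulting matrix is
reduced and satisfies (a)--(d). This proves the claim.

Let $A_k$ be the matrix obtained in this way from the solution $(k,1,0)$ of
\eqref{switch}. It can be computed from $k$. Let
$\lambda_1,\ldots,\lambda_{r-2}$ be the thin forms that appear in (a)--(d),
and put
\[
\lambda_{r-1}(A)=A_{41},\qquad\lambda_r(A)=A_{51}.
\]
The system \eqref{system} then consists of (a)--(d) together with $A_{41}=k$
and $A_{51}=-1$. By the claim, it has an integer solution of rank at most two
if and only if \eqref{switch} has an integer solution with $(z,w)=(k,-1)$,
that is, if and only if $k\in K$. Any such matrix is reduced by (a).
\end{proof}

\begin{thebibliography}{CKMVW}

\bibitem[CKMVW]{CKMVW} M. \v{C}adek, M. Kr\v{c}\'al, J. Matou\v{s}ek,
L. Vok\v{r}\'inek and U. Wagner, \emph{Extendability of continuous maps is
undecidable}, Discrete Comput. Geom. \textbf{51} (2014), 24--66.

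\bibitem[CMPP]{CMPP} R. Cardona, E. Miranda, D. Peralta-Salas and F. Presas,
\emph{Constructing Turing complete Euler flows in dimension 3}, Proc. Natl.
Acad. Sci. USA \textbf{118} (2021).

\bibitem[CGM]{CGM} K. Cieliebak, \'A. Gonz\'alez-Prieto and E. Miranda,
\emph{Computable functions as Reeb flows}, arXiv:2607.10022.

\bibitem[FK]{FK} P. Franek and M. Kr\v{c}\'al, \emph{Robust satisfiability of
systems of equations}, J. ACM \textbf{62} (2015), Art. 26.

\bibitem[GG]{GG} V. Ginzburg and B. G\"urel, \emph{Action and index spectra
and periodic orbits in Hamiltonian dynamics}, Geom. Topol. \textbf{13} (2009),
2745--2805.

\bibitem[HK]{HK} P. Haim-Kislev and O. Karin, \emph{Approximation of
generating function barcode for Hamiltonian diffeomorphisms},
arXiv:2204.02288.

\bibitem[Ho]{Ho} H. Hofer, \emph{On the topological properties of symplectic
maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 25--38.

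\bibitem[LM]{LM} F. Lalonde and D. McDuff, \emph{The geometry of symplectic
energy}, Ann. of Math. \textbf{141} (1995), 349--371.

\bibitem[LMP]{LMP} F. Lalonde, D. McDuff and L. Polterovich,
\emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent.
Math. \textbf{135} (1999), 369--385.

\bibitem[LV]{LV} K. Leipold and F. Vallentin, \emph{Computing the EHZ capacity
is NP-hard}, Proc. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem[Ma]{Ma} Yu. Matiyasevich, \emph{Hilbert's Tenth Problem}, MIT Press,
1993.

\bibitem[M02]{M02} D. McDuff, \emph{Geometric variants of the Hofer norm},
J. Symplectic Geom. \textbf{1} (2002), 197--252.

\bibitem[M10]{M10} D. McDuff, \emph{Monodromy in Hamiltonian Floer theory},
Comment. Math. Helv. \textbf{85} (2010), 95--133.

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and
Symplectic Topology}, second edition, AMS Colloquium Publications 52, 2012.

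\bibitem[MSl]{MSl} D. McDuff and J. Slimowitz, \emph{Hofer--Zehnder capacity
and length minimizing Hamiltonian paths}, Geom. Topol. \textbf{5} (2001),
799--830.

\bibitem[MT]{MT} D. McDuff and S. Tolman, \emph{Topological properties of
Hamiltonian circle actions}, Int. Math. Res. Pap. (2006), Art. 72826.

\bibitem[McL]{McL} M. McLean, \emph{Computability and the growth rate of
symplectic homology}, arXiv:1109.4466.

\bibitem[Oh05a]{Oh05a} Y.-G. Oh, \emph{Construction of spectral invariants of
Hamiltonian paths on closed symplectic manifolds}, in: The Breadth of
Symplectic and Poisson Geometry, Birkh\"auser, 2005, 525--570.

\bibitem[Oh05b]{Oh05b} Y.-G. Oh, \emph{Spectral invariants, analysis of the
Floer moduli space, and geometry of the Hamiltonian diffeomorphism group},
Duke Math. J. \textbf{130} (2005), 199--295; and \emph{Spectral invariants and
the length minimizing property of Hamiltonian paths}, Asian J. Math.
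\textbf{9} (2005), 1--18.

\bibitem[Sc]{Sc} M. Schwarz, \emph{On the action spectrum for closed
symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000),
419--461.

\bibitem[Se97]{Se97} P. Seidel, \emph{$\pi_1$ of symplectic automorphism
groups and invertibles in quantum homology rings}, Geom. Funct. Anal.
\textbf{7} (1997), 1046--1095.

\bibitem[Se08]{Se08} P. Seidel, \emph{A biased view of symplectic cohomology},
in: Current Developments in Mathematics 2006, International Press, 2008,
211--253.

\bibitem[U]{U} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci.
\'Ec. Norm. Sup\'er. \textbf{46} (2013), 57--128.

\end{thebibliography}
\end{document}
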